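\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\textbf{Two-Crested Stokes Waves from Bifurcation\\ to the Limiting Form}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study symmetric gravity waves on deep water with two crests in each period, known as class II Stokes waves. Computations suggest that they form separate branches, each running from a period-doubling point to a limiting wave of its own. We prove that there are infinitely many such branches. The two crests of a class II wave never have the same height, and the number of crossings between the wave and its half-period shift cannot change along a branch. For each $n\ge1$ we construct a branch with $4n+2$ crossings per period. It starts at a one-crested Stokes wave and approaches a limiting form in which every other crest is a corner of $120$ degrees, while the remaining crests stay smooth. The proofs use no smallness assumption and no numerical input.
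\end{abstract}

\section*{Introduction}

Periodic gravity waves of permanent form go back to Stokes (1847). Those with one crest per period are called class I by Chen \& Saffman (1980), and they make up the primary branch. Toland (1978) showed that a limiting class I wave exists. Its corner of $120$ degrees was established by Amick, Fraenkel \& Toland (1982) and by Plotnikov (1982).

Chen \& Saffman (1980) also computed class II waves, which have two unequal crests per period. Further period-doubling points and branches were computed by Vanden-Broeck (1983, 2017) and Dyachenko \& Semenova (2023). Semenova (2024) followed two branches to large steepness and found them to be disconnected. She conjectured that there are infinitely many branches, each with its own limiting wave, and that on the first branch only the taller crest develops a corner.

The rigorous theory has concentrated on the bifurcation points. Plotnikov (1992) showed that the Morse index grows without bound near a limiting wave. Buffoni, Dancer \& Toland (2000a,b) used this to obtain subharmonic bifurcations from the primary branch. Kozlov (2022, 2023) obtained such bifurcations with vorticity, as well as continua of subharmonic waves. Recently, Dyachenko, Marangell \& Pelinovsky (2026) derived a normal form for the stability spectrum at a period-doubling point, and Li \& Yang (2026) described the unstable spectrum of near-limiting class I waves. To our knowledge, none of this work determines the shape of class II waves far from the bifurcation, separates their branches, or shows how the branches end. These are the questions addressed here.

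We scale gravity to one and the period to $2\pi$. Let $z(w)=x+iy$ map the half-plane $w=u+iv$, $v\le0$, conformally onto the fluid, with $z-w$ bounded and periodic. Periodic functions of $w$ are also regarded as functions of $\zeta=e^{-iw}$ in the unit disc. Let $\hat H$ be the Hilbert transform, and let $\hat k=-\hat H\partial_u$ be the operator with symbol $|k|$. On the surface $v=0$ we have $x_u=1+\hat ky$, and a wave of speed $c$ satisfies the Babenko (1987) equation
\begin{equation}\label{bab}
F(c,y):=(c^2\hat k-1)y-\tfrac12\hat ky^2-y\hat ky=0.
\end{equation}
By a \emph{wave} we mean a nonconstant periodic solution $y\in H^3$ with $c>0$ and $2y<c^2$.

Equation \eqref{bab} says that $(c^2-2y)\overline{z'}$ extends holomorphically to the disc, with value $c^2$ at $\zeta=0$. The product of this extension with $z'$ is real on the circle, so it equals $c^2$. Hence $z'\ne0$, and we may write
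\[
W=c/z'=qe^{i\theta},\qquad \Omega=\log W=\tau+i\theta .
\]
Up to sign, $W$ is the complex velocity in the moving frame. It equals $c$ at $\zeta=0$, and on the surface
\begin{equation}\label{bern}
q^2=c^2-2y,\qquad y_u=-\frac cq\sin\theta,\qquad \tau_u=\theta_v=\frac{c\sin\theta}{q^3}.
\end{equation}
The solution continues analytically across the surface wherever $q>0$ (Lewy 1952).

A \emph{class I wave} is scaled to have period $\pi$. It is an even wave with $y_u<0$ on $(0,\pi/2)$. A \emph{class II wave} is an even wave that is not $\pi$-periodic and has
\begin{equation}\label{pattern}
y_u<0\ \text{ on }(0,u_0),\qquad y_u>0\ \text{ on }(u_0,\pi)
\end{equation}
for some $u_0\in(0,\pi)$. After a shift by $\pi$, we assume that $y(0)\ge y(\pi)$. A \emph{limiting class II wave} is a limit of class II waves that satisfies \eqref{pattern} and has $q=0$ exactly at $u\in2\pi\mathbb Z$. The convergence of $c$, $y$ and $W$ is required to be uniform, and smooth away from these points.

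For all these waves $|\theta|\le\pi/2$, by a classical pressure argument (Spielvogel 1970). The pressure $\Pi=(c^2-q^2)/2-y$ is superharmonic, vanishes on the surface and grows with depth. The Hopf lemma gives, on the surface,
\begin{equation}\label{V}
V:=cq^{-3}\cos\theta-\theta_u=-\Pi_v/q^2>0 .
\end{equation}
By symmetry $\theta=0$ at the crests. Since $(\Re W)_u=V\Im W$, the function $\Re W$ increases as we descend from a crest. Thus $|\theta|<\pi/2$ for regular waves of either class.

\section*{Wave Profiles and Discussion}

Let $L=D_yF$ be the linearized Babenko operator. It is self-adjoint, and it is Fredholm of index zero from $H^3$ to $H^2$. Let $\mathcal A$ be the space of even functions with $\varphi(u+\pi)=-\varphi(u)$. For $\pi$-periodic even $y$, denote the eigenvalues of $L$ on $\mathcal A$ by $\Lambda_0\le\Lambda_1\le\cdots$. A class I wave with $\Lambda_n=0$ is called a \emph{period-doubling point of order $n$}. We compare a wave with its half-period shift through
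\[
d(u)=y(u)-y(u+\pi).
\]

\begin{theorem}\label{t1}
A wave, symmetric or not, has no horizontal inflection point: $y_u=0$ implies $y_{uu}\ne0$. The number of crests per period is therefore constant on every connected set of waves.
\end{theorem}

\begin{theorem}\label{t2}
Every class II wave, regular or limiting, has $y(0)>y(\pi)$, and all zeros of $d$ are simple. The number $n$ of zeros in $(0,\pi/2)$, which we call the \emph{index}, is therefore constant on every connected set of class II waves.
\end{theorem}

\begin{theorem}\label{t3}
For every $n\ge1$ there is a continuous path of waves, parametrized by $t\in[0,\infty)$, with the following properties.
\begin{enumerate}
\item[(i)] At $t=0$ the wave is a period-doubling point of order $n$. For $t>0$ it is a class II wave of index $n$.
\item[(ii)] As $t\to\infty$, $q(0)\to0$ while $q(\pi)$ stays bounded away from zero. Every sequence $t_j\to\infty$ has a subsequence along which the waves converge to a limiting class II wave of index $n$. This wave has a corner of $120$ degrees at $u\in2\pi\mathbb Z$ and is analytic elsewhere, including at its lower crests.
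\item[(iii)] The operator $L$ is singular on even functions for arbitrarily large $t$.
\end{enumerate}
Moreover, a period-doubling point has only one order, and class II waves of index $n$ can accumulate at a class I wave only if it is a period-doubling point of order $n$.
\end{theorem}

The paths are thus pairwise disjoint, and so are their sets of limiting waves. No continuous family of class II waves joins period-doubling points of different orders. Dyachenko \& Semenova (2023) computed such points at steepness $0.128903$, $0.140487$ and $0.141032049$. If these have orders $1$, $2$ and $3$, as their ordering suggests, then the last assertion of Theorem~\ref{t3} explains the separation observed by Semenova (2024).

The main new ingredient is a comparison of the two crests in the plane of the complex velocity (Lemma~\ref{key}). It proves Theorem~\ref{t2}, and it later keeps the lower crest away from stagnation. The use of a nodal count to separate global branches is due to Rabinowitz (1971).

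\subsection*{Crests and troughs}

\begin{proof}[Proof of Theorem~\ref{t1}]
We use the commutator
\[
K(u):=2y\hat ky-\hat ky^2=\frac1\pi\int_{\mathbb R}\left(\frac{y(u)-y(s)}{u-s}\right)^2ds,
\]
whose positivity is familiar from Toland (2002). Equation \eqref{bab} reads $q^2\hat ky=y-K/2$. Since $c\Re W=q^2(1+\hat ky)$ and $2y=c^2-q^2$, it follows that
\begin{equation}\label{gram}
K=c^2+q^2-2cq\cos\theta=|W-c|^2.
\end{equation}
Suppose that $y_u=y_{uu}=0$ at some point $u$. By \eqref{bern}, $q_u=q_{uu}=\sin\theta=\theta_u=0$ there, so \eqref{gram} gives $K''(u)=0$. But differentiation under the integral gives
\[
K''(u)=\frac6\pi\int_{\mathbb R}\frac{(y(u)-y(s))^2}{(u-s)^4}\,ds>0 .\qedhere
\]
\end{proof}

Identity \eqref{gram} passes to uniform limits at points near which the convergence is smooth and $q>0$. Theorem~\ref{t1} therefore also holds at the regular points of such limits.

\subsection*{The two crests in the hodograph plane}

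Fix a class II wave, regular or limiting, and put
\[
q_1=q(0)\ \le\ q_2=q(\pi)\ <\ q_0=q(u_0).
\]
By \eqref{bern} and Theorem~\ref{t1}, $W'\ne0$ at the regular points of the surface. The descending faces $0<u<u_0$ and $\pi<u<2\pi-u_0$ are mapped by $W$ onto arcs $C_1$ and $C_2$ in the upper half-plane. The arc $C_j$ joins $q_j$ to $q_0$, and in polar coordinates it is a graph over $q$. Let $U_j$ be the region between $C_j$ and the real axis, and let $U=U_1\cap U_2$.

The image of a whole period is the sum of the two Jordan curves formed by $C_j$ and its mirror image. By the argument principle, $W$ takes no value more than twice in the disc, and it takes each value inside both curves exactly twice.

The function $\Im W$ vanishes on the lines $u=0,\pi,2\pi$. By the maximum principle, the set $\{\Im W>0\}$ has two components $N_1,N_2$ in the strip $0<u<2\pi$, one below each descending face. The boundary of $N_j$ is mapped into $C_j\cup\mathbb R$, with $C_j$ covered once. Hence $W$ maps $N_j$ conformally onto $U_j$. Denote the inverse by $w_j$. The function $\zeta_j=e^{-iw_j}$ is continuous on the closure of $U$, because its cluster set at a boundary point is connected and finite.

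Let $q_b$ be the maximum of $W$ on the diameter $-1\le\zeta\le1$, so that $\max(c,q_2)\le q_b<q_0$. If a real value has a nonreal preimage inside the disc, then it and all nearby real values have a conjugate pair of preimages. They can have no other. Consequently,
\begin{equation}\label{real}
\text{the real values of $W$ inside the disc and off the diameter are those in }(q_b,q_0).
\end{equation}

On $U$ we define
\[
h=w_1-w_2+\pi,\qquad \ell=z(w_1)-z(w_2)+\pi,\qquad a=\Re h,\qquad b=\Im\ell .
\]
Then $d\ell=c\,dh/W$. On the interval $I=(q_b,q_0]$ we have $w_2=2\pi-\overline{w_1}$, so
\begin{equation}\label{onI}
h=2\Re w_1-\pi,\qquad b=0\qquad\text{on }I .
\end{equation}
The function $h$ is not constant. Otherwise the wave would have the period $2\pi-2u_0$, which would carry one crest to the other and so equal $\pi$. Let $Z$ be the set where $\Im h=0$ in the closure of $U$.

\begin{lemma}\label{key}
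On $Z\cap U$ we have $ab>0$.
\end{lemma}

\begin{proof}
We have $\Im h=\log|\zeta_1/\zeta_2|$, which is infinite where exactly one $\zeta_j$ vanishes. If both vanish at a point, then $\zeta=0$ is a double preimage, so $\zeta_1/\zeta_2\to-1$ and $h,b\to0$ there. Thus $Z$ is compact, and $a,b$ are continuous on it.

We claim that $a=0$ or $b=0$ at each point of $Z\cap\partial U$. On $C_1\cup C_2$, endpoints included, one of the $w_j$ is real, and hence both are. The two surface points have the same speed, so $b=0$ by \eqref{bern}. On $(q_2,q_0)$, the points $\zeta_1,\zeta_2$ are the two preimages of a real value. If they are conjugate or equal, then $b=0$. Otherwise they are real and opposite, so $(\Re w_1,\Re w_2)$ is $(0,\pi)$ or $(\pi,2\pi)$, and $a=0$. This proves the claim.

From each point of $Z\cap U$ there issue an arc of $Z$ on which $a$ increases and one on which it decreases. Along any arc of $Z\cap U$,
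\begin{equation}\label{mono}
db=c\Im(1/W)\,da,\qquad \Im(1/W)<0 .
\end{equation}
Let $P\in Z\cap U$ have $b(P)\ge0$. Moving a little along $Z$, we reach a point $P'$ with $a(P')<a(P)$ and $b(P')>0$. Maximize $b$ over $Z\cap\{a\le a(P')\}$. The maximum is positive, and by \eqref{mono} it is not attained in $U$. It is therefore attained at a boundary point with $a=0$, which shows that $a(P)>0$. In the same way, $b(P)\le0$ implies $a(P)<0$.
\end{proof}

Lemma~\ref{key} and \eqref{mono} have the following consequence.
\begin{quote}
$(*)$ If $P\in Z\cap\partial U$ and $b(P)=0$, then no arc of $Z\cap U$ issues from $P$ with $|a|$ strictly increasing.
\end{quote}
Indeed, $b$ would have the sign opposite to $a$ on such an arc.

To apply $(*)$ we need the local form of $h$ near a regular crest or trough. Let $t$ be the coordinate $w$ centered at such a point, let $\tau_0$ be the value of $\tau$ there, and put $E=ce^{-3\tau_0}$. On the surface
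\[
\theta=\kappa t+\mu t^2+\nu t^3+O(t^4),\qquad
\tau-\tau_0=E\left(\tfrac12\kappa t^2+\tfrac13\mu t^3\right)+O(t^4),
\]
where $\kappa\ne0$ by Theorem~\ref{t1}, and the second expansion follows from \eqref{bern}. In terms of $\xi=-i(\Omega-\tau_0)$, the inverse series is
\begin{equation}\label{inv}
t=\frac\xi\kappa-\frac{A}{\kappa^3}\xi^2+\left(\frac{2A^2}{\kappa^5}-\frac B{\kappa^4}\right)\xi^3+O(\xi^4),
\qquad A=\mu-\frac{iE\kappa}2,\quad B=\nu-\frac{iE\mu}3 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t2}]
If $d=d_u=0$ at some point, then $W(u)=W(u+\pi)$, by \eqref{bern} and $|\theta|\le\pi/2$. Since $d$ is even, this covers the case $y(0)=y(\pi)$. So it is enough to show that $W(u)\neq W(u+\pi)$ for real $u$. By reflection we may assume that a common value $P$ has $\Im P\ge0$. Then $h(P)=b(P)=0$.

In each case below, $h$ continues analytically to a neighborhood of $P$. If $h-h(P)$ vanishes to order $m$, its imaginary part vanishes on $2m$ arcs that leave $P$ at equal angles. The function $a$ increases and decreases on these arcs alternately. A point of such an arc lies in $U$ if $\Im W>0$ and $\Im w_1<0$, because $\Im w_2=\Im w_1$.

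\emph{The faces.} Let $\Im P>0$, and regard $h$ as a function of $w_1$. If $m\ge2$, one of the arcs enters $\Im w_1<0$. If $m=1$, then
\[
\frac{dh}{dw_1}=1-\frac{\Omega'(w_1)}{\Omega'(w_2)}\ne0 .
\]
By \eqref{bern}, the two values of $\Omega'$ have the same nonzero real part. Their ratio is therefore not real, and the arcs cross the surface transversally. Both alternatives contradict $(*)$.

\emph{The crests.} Let $P=q_1=q_2$. We use \eqref{inv} with $\mu=0$ and $\kappa=\kappa_1,\kappa_2>0$. If $\kappa_1=\kappa_2$, then $m\ge3$. Since $U$ is asymptotically a quadrant at $P$, it contains one of the arcs. If $\kappa_1\ne\kappa_2$, then
\[
h=\left(\frac1{\kappa_1}-\frac1{\kappa_2}\right)\left[\xi+\frac{iE}2\left(\frac1{\kappa_1}+\frac1{\kappa_2}\right)\xi^2+O(\xi^3)\right].
\]
On the arc with $s=\Re\xi>0$ we find
\[
\Im\xi=-\frac E2\left(\frac1{\kappa_1}+\frac1{\kappa_2}\right)s^2+O(s^3),\qquad
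\Im w_1=-\frac{Es^2}{2\kappa_1\kappa_2}+O(s^3)<0 .
\]
Again $(*)$ is contradicted.

\emph{The troughs.} It remains to exclude $P=q_0$. We prove more, namely that $a\ne0$ on all of $I$. The two troughs are mirror images, so they have the same $\kappa$ and $\nu$ and opposite values of $\mu$. By \eqref{inv},
\begin{equation}\label{trough}
h-h(q_0)=-\frac{2\mu}{\kappa^3}\left(\xi^2+\frac{5iE}{3\kappa}\xi^3\right)+O(\xi^4).
\end{equation}
Suppose that $a(Q)=0$ with $Q\in I$, and let $P$ now denote a point where $|a|$ is largest on $[Q,q_0]$. Then $m\ge2$ at $P$, by \eqref{trough} if $P=q_0$ and by maximality otherwise. Consider the arc that leaves $P$ at the angle $\pi-\pi/m$. It is adjacent to the real axis to the left of $P$, where $|a|\le|a(P)|$ unless $a(P)=0$. In either case $|a|$ increases along it.

This arc lies in $U$ if $P<q_0$, and also if $P=q_0$ and $m\ge3$. If $P=q_0$ and $m=2$, then $\mu\ne0$. Writing $s=\Re\xi>0$, we obtain from \eqref{trough} and \eqref{inv}
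\[
\Im\xi=-\frac{5E}{6\kappa}s^2+O(s^3),\qquad \Im w_1=-\frac{Es^2}{3\kappa^2}+O(s^3)<0 .
\]
So the arc lies in $U$ in every case, contrary to $(*)$.
\end{proof}

Together with \eqref{real} and \eqref{onI}, the last step shows that
\begin{equation}\label{mid}
\theta\ne0\quad\text{on the whole half-line }u=\pi/2,\ v\le0 .
\end{equation}

\subsection*{Bounds and the corner flow}

Suppose that $\theta>0$ in the square $(0,r)\times(-r,0]$. Apply Green's formula there to $\theta$ and $T=\sin(\pi u/r)\sinh(\pi(v+r)/r)$. It gives
\[
\int_0^r\theta_vT\,du\le\frac\pi r\coth\pi\int_0^r\theta T\,du\qquad\text{on }v=0 .
\]
Since $q$ increases on $(0,r)$, \eqref{bern} gives $\theta_v\ge2c\theta/(\pi q(r)^3)$. Also $(q^3)_u=3c\sin\theta$. Hence
\begin{equation}\label{two}
cr/5\le q(r)^3\le q(0)^3+3cr .
\end{equation}
The same argument applies to the right of the crest at $u=\pi$.

\begin{lemma}\label{bounds}
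The speeds of all class I and class II waves lie in a fixed compact subset of $(0,\infty)$. For each $\delta>0$, the waves of these classes with $q(0)\ge\delta$ form a precompact set in $C^\infty$.
\end{lemma}

\begin{proof}
The mean of $\tau$ is $\log c$, so $q=c$ somewhere, and $|q^3-c^3|\le3\pi c$. If $c^2>1+3\pi$, then $cq^{-3}<1$. This contradicts
\[
\int\theta^2\,du\le\int\theta\hat k\theta\,du=\int cq^{-3}\theta\sin\theta\,du .
\]

By the maximum principle, $\theta>0$ in a half-strip of width $\pi/2$ to the right of one of the crests. For class II waves this uses \eqref{mid}. Then \eqref{two} gives $q^3\ge\pi c/20$ on an interval of length $\pi/4$. On the other hand, $\Re(W/c)^{1/2}$ has mean one and $|\theta|<\pi/2$, so the mean of $(q/c)^{1/2}$ is at most $\sqrt2$. This bounds $c$ from below.

Finally, $q(0)$ is the minimum of $q$. On any interval where $q$ is bounded below, the condition $\theta_v=\tau_u=cq^{-3}\sin\theta$ and the bound on $\theta$ give bounds on all derivatives by the usual elliptic bootstrap.
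\end{proof}

If $q(0)$ is small, then $|W|<c$ in a square of fixed size next to that crest, because $|W|$ is subharmonic and $q^3$ is uniformly Lipschitz. By \eqref{real}, $\theta$ does not vanish there. Thus \eqref{two} holds for all $r$ below a fixed constant. This is also true for class I waves, and at the crest $u=\pi$ when $q(\pi)$ is small.

We use the following uniqueness theorem of Varvaruca (2006), which extends that of Amick, Fraenkel \& Toland (1982). \emph{The only solution of}
\begin{equation}\label{aft}
\theta(u)=\frac1{3\pi}\int_0^\infty\log\left|\frac{u+s}{u-s}\right|\frac{\sin\theta(s)}{\int_0^s\sin\theta}\,ds,\qquad u>0,
\end{equation}
\emph{with $\inf\theta>0$ and $\theta\le\pi/2$ is $\theta\equiv\pi/6$.}

\begin{lemma}\label{corner}
Consider a sequence of class I or class II waves, or of limiting class II waves, and scales $\rho\to0$ with $q(0)^3/\rho\to0$. Then
\[
(c\rho)^{-1/3}W(\rho w)\longrightarrow W_*(w)=(3iw/2)^{1/3}
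\]
smoothly on compact subsets of $\{v\le0,\ w\ne0\}$. The same holds at the crest $u=\pi$ if $q(\pi)^3/\rho\to0$.
\end{lemma}

\begin{proof}
Limiting waves inherit \eqref{two} and the sign of $\theta$. By \eqref{two} and local elliptic estimates, a subsequence converges. On $u>0$, $v=0$, the limit satisfies
\[
0\le\theta\le\frac\pi2,\qquad q^3=3\int_0^u\sin\theta\ge\frac u5,\qquad \theta_v=\frac{\sin\theta}{q^3}\le\frac5u .
\]
The Neumann potential of the odd function $\theta_v$ is bounded. By reflection and Liouville's theorem it equals $\theta$, which gives \eqref{aft}. For $s<u$ the logarithm is at least $2s/u$, so
\[
\theta(u)\ge\frac2{3\pi u}\int_0^u\sin\theta\ge\frac2{45\pi}.
\]
Hence $\theta=\pi/6$, and the limit is $W_*$.
\end{proof}

\subsection*{Period-doubling points}

We recall the transformation of Plotnikov (1992); see also Buffoni, Dancer \& Toland (2000b). Let $f$ be the holomorphic variation of $z$ with even imaginary part $\varphi$, and put $\psi=\Im(f/z')$. Near a wave,
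\[
2F=Rx_u-\hat H(Ry_u),\qquad R=c^2-2y-c^2|z'|^{-2}.
\]
At a wave, the variation of $R$ is $2q^2(\hat k-V)\psi$, with $V$ as in \eqref{V}. It follows that
\begin{equation}\label{plot}
\int\varphi L\varphi\,du=c^2\int\psi(\hat k-V)\psi\,du ,
\end{equation}
and that $L\varphi=0$ is equivalent to either of the surface conditions
\begin{equation}\label{lin}
\psi_v=V\psi,\qquad x_u\varphi_v+y_u\varphi_u=c^2q^{-4}\varphi .
\end{equation}
The map $\varphi\mapsto\psi$ is invertible on even functions, and for a class I wave it preserves $\mathcal A$. The eigenvalues $\lambda_0\le\lambda_1\le\cdots$ of $\hat k-V$ on $\mathcal A$ then have the same signs as the $\Lambda_n$.

\begin{lemma}\label{sturm}
At a period-doubling point of order $n$, the kernel of $L$ in $\mathcal A$ is spanned by one function $\varphi$. All its zeros are simple, $\varphi(0)\ne0$, and it has exactly $n$ zeros in $(0,\pi/2)$.
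\end{lemma}

\begin{proof}
We study nodal domains of harmonic extensions, in the spirit of Frank \& Lenzmann (2013). Work in $\Sigma=(0,\pi/2)\times(-\infty,0)$, and call its side $u=0$ the axis. Let $\eta$ be the harmonic extension of one of the following:
\begin{itemize}
\item a nonzero kernel element $\varphi$;
\item an eigenfunction $\psi_j$ of $\hat k-V$ with eigenvalue $\lambda=\lambda_j\le0$;
\item the Green function $\Gamma_\lambda=(\hat k-V-\lambda)^{-1}\sum_l(-1)^l\delta_{l\pi}$, for a $\lambda<0$ that is not an eigenvalue.
\end{itemize}
In each case $\eta_u=0$ on the axis, $\eta=0$ on $u=\pi/2$, and $\eta$ decays exponentially with depth. The function $\Gamma_\lambda$ tends to $+\infty$ logarithmically at the crest.

\emph{Every nodal domain reaches both the surface and the axis at points where $\eta\ne0$.} For the surface this is the maximum principle. Suppose that $\eta>0$ in a nodal domain that does not reach the axis. Take $\Psi=\Im W^2$ in the first case and $\Psi=\Im W$ in the others. Then $\Psi$ is harmonic, positive in $\Sigma$ and zero on both sides. On the surface, \eqref{bern} and \eqref{lin} give
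\[
\Psi\eta_v-\eta\Psi_v=(2q^2\sin^2\!\theta\;\eta)_u\qquad\text{or}\qquad \Psi\eta_v-\eta\Psi_v=\lambda\Psi\eta,
\]
respectively. In Green's formula for $\Psi$ and $\eta$ over the domain, the surface contributes a nonpositive amount and the sides contribute zero. The nodal lines in $\Sigma$ contribute a strictly negative amount. This is impossible.

Consequently, a path through a nodal domain that joins two surface points cannot enclose points of the opposite sign. The same holds for a path that joins two points of the axis.

\emph{All zeros on the surface are simple.} At a multiple zero the boundary condition gives $\nabla\eta=0$. The leading Taylor term has degree $m\ge2$, and its $m$ nodal rays in the lower half-plane are transversal to the surface. Thus $\Sigma$ contains a sector of constant sign that is not adjacent to the surface. This includes the corners of $\Sigma$, where $m$ is even at $u=0$ and odd at $u=\pi/2$. The nodal domain of that sector contains a path from the zero to another surface point. This path encloses a neighboring sector of the opposite sign, a contradiction.

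In particular $\varphi(0)\ne0$ and $\psi_j(0)\ne0$, so all nonpositive eigenvalues are simple. The enclosure property also shows that distinct sign intervals of the surface belong to distinct nodal domains. The same arguments apply on the axis. So if $\eta$ has $N$ zeros in $(0,\pi/2)$, it has $N+1$ nodal domains and $N$ zeros on the axis. On the axis $\varphi=z'\psi$ with $z'>0$. It therefore suffices to count the zeros of $\psi_n$.

\emph{The count.} Let $\psi_j$ have $N_j$ zeros in $(0,\pi/2)$, for $j\le n$. Courant's theorem gives $N_j\le j$. For $j<n$ and $\lambda\in(\lambda_j,\lambda_{j+1})$, the zeros of $\Gamma_\lambda$ are simple and stay away from the crest, so their number $N$ is constant. Near a simple eigenvalue $\lambda_i$,
\[
\Gamma_\lambda=\gamma_i\frac{\psi_i(0)\psi_i}{\lambda_i-\lambda}-\frac1\pi\log|u|+O(1),\qquad\gamma_i>0,
\]
where the remainder is bounded on $(0,\pi/2]$ and bounded in $C^1$ away from the crest. As $\lambda\uparrow\lambda_{j+1}$, the first two terms are both positive near the crest, so $N=N_{j+1}$. As $\lambda\downarrow\lambda_j$, they have opposite signs there, so $N\ge N_j+1$. Hence $N_j=j$.
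\end{proof}

For the corner flow $W_*$ the potential is $V=1/(\sqrt3|u|)$. Use the polar angle $\alpha=\arg(iw)\in[0,\pi/2]$. Separation of variables in $\psi_v=V\psi$ gives a regular Sturm--Liouville problem in $\alpha$, whose eigenfunctions are $\cosh\sigma_0\alpha$ and $\cos\sigma_j\alpha$, $j\ge1$. Here
\begin{equation}\label{modes}
\sigma_0\tanh\frac{\pi\sigma_0}2=\frac1{\sqrt3},\qquad -\sigma_j\tan\frac{\pi\sigma_j}2=\frac1{\sqrt3},\qquad\sigma_j>1 .
\end{equation}
These exponents are known from Grant (1973) and Longuet-Higgins \& Fox (1977). The next lemma is Plotnikov's observation, adapted to our setting.

\begin{lemma}\label{morse}
As $q(0)\to0$, the number of negative eigenvalues of $L$ tends to infinity. This holds on $\mathcal A$ for class I waves and on even functions for class II waves.
\end{lemma}

\begin{proof}
For $\psi=g(\log|w|)\cosh\sigma_0\alpha$, the form $\iint|\nabla\psi|^2-\int V\psi^2$ of the corner flow is a positive multiple of $\int(g'^2-\sigma_0^2g^2)$. It is negative for arbitrarily many $g$ with disjoint compact supports. By Lemma~\ref{corner} with $\rho=q(0)$, it remains negative on their span for the rescaled waves. Passing to the harmonic extension only lowers the Dirichlet integral, and \eqref{plot} completes the proof.
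\end{proof}

\subsection*{The lower crest}

\begin{lemma}\label{lower}
For each $n$ there is $\delta_n>0$ such that $q(\pi)\ge\delta_n$ for all class II waves of index $n$.
\end{lemma}

\begin{proof}
Suppose that $q(\pi)\to0$ along a sequence of index $n$. Then $q(0)\to0$ as well. We magnify the difference of the two crests at an intermediate scale.

\emph{Compactness.} Put $D(w)=\Omega(w)-\Omega(w+\pi)$. On the surface $D\ne0$, and $\Re D$ has the same $4n+2$ zeros per period as $d$. So $\arg D$ has oscillation at most $(4n+3)\pi$ over a period. It follows that $D=\mathcal Be^{\Phi}$, where $\mathcal B$ is a Blaschke product in $\zeta$, and both its degree and $\sup|\Im\Phi|$ are bounded in terms of $n$.

Along a subsequence we can choose $\rho\to0$ with $q(\pi)^3/\rho\to0$, such that each of the boundedly many zeros of $D$ in $|u|\le\pi$ has $|w|/\rho\to0$ or $\infty$. Then $|\mathcal B|\to1$ at $w=-i\rho$. Since $|\Phi'|\le C/|v|$, we obtain
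\begin{equation}\label{growth}
\frac{|D(\rho w)|}{|D(-i\rho)|}\le C\left(\frac{1+|w|^2}{|v|}\right)^{C}.
\end{equation}

Subtracting the two copies of \eqref{bern} gives a surface condition $\Re D'=g_1\Re D+g_2\Im D$. By Lemma~\ref{corner}, its rescaled coefficients converge smoothly for $u\ne0$, and the limit of $g_2$ does not vanish. Estimate \eqref{growth} bounds the boundary values locally in a negative Sobolev space. Each use of the surface condition gains one derivative for $\Re D$, and hence for $D$. So a subsequence of $D(\rho w)/|D(-i\rho)|$ converges smoothly away from $w=0$ to a nonzero limit. The same estimates on dyadic annuli show that the limit grows at most like a power of $|w|$ at zero and at infinity.

\emph{The limit.} Let $f=z(w)-z(w+\pi)+\pi$. Then $f'=z'(1-e^D)$ and $\Re f=0$ on the axis. On the surface, $\Im f=d=q^2(e^{-2\Re D}-1)/2$. After rescaling and normalization, $f$ therefore converges to a nonzero solution $f_*$ of the problem linearized at the corner flow. Put $X=f_*W_*$. By \eqref{lin}, $\Im X$ satisfies the Robin problem that led to \eqref{modes}. Expand it in the angular eigenfunctions. The growth bound leaves only finitely many terms, so $X$ is a finite combination of the powers
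\[
i(iw)^\sigma,\qquad \sigma=\pm i\sigma_0,\ \pm\sigma_1,\ \pm\sigma_2,\dots
\]

Suppose that only $\pm i\sigma_0$ occur. On $u>0$, the function $\Im f_*$ is then a multiple of $u^{-1/3}\cos(\sigma_0\log u+\text{const})$. The multiple is nonzero, because otherwise the surface condition would force the limit of $D$ to vanish. Hence $d$ has more than $n$ zeros in $(0,\pi/2)$ far along the sequence, a contradiction.

So a real exponent occurs. Regard $X$ as a function of $W=W_*$ in the sector $0<\arg W<\pi/6$. Linearize the relation $z'(w_1)=z'(w_2)$ that defines $h$. We find that positive multiples of the rescaled $h$ and $\ell$ converge to
\[
h_*=WX_W-X,\qquad \ell_*=X_W .
\]
By Lemma~\ref{key} and Hurwitz's theorem,
\begin{equation}\label{sign}
\Re h_*\,\Im\ell_*\ge0\quad\text{wherever }\Im h_*=0 .
\end{equation}
This property survives dilations of $W$ and passage to limits. Dilating towards zero or infinity, we may replace $X$ by its dominant term $i\gamma W^\beta$, where $\gamma\ne0$ and $\beta=\pm3\sigma_j$ are real. Since $|\beta|>3$, the ray $\arg W=\pi/(2|\beta|)$ lies in the sector. On this ray $X$ is real and nonzero, $h_*=(\beta-1)X$, and
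\[
\Re h_*\,\Im\ell_*=\beta(\beta-1)X^2\Im(1/W)<0 .
\]
This contradicts \eqref{sign}.
\end{proof}

\subsection*{Continuation to the limiting waves}

\begin{proof}[Proof of Theorem~\ref{t3}]
Write $y=p+\varepsilon\varphi$, where $p$ is even and $\pi$-periodic, $\varphi\in\mathcal A$ and $\varphi(0)=1$. Since $F$ is quadratic in $y$, for $\varepsilon>0$ equation \eqref{bab} is equivalent to
\begin{equation}\label{sys}
F(c,p)-\varepsilon^2\left(\tfrac12\hat k\varphi^2+\varphi\hat k\varphi\right)=0,\qquad L(c,p)\varphi=0,\qquad\varphi(0)=1 .
\end{equation}
For each $\varepsilon\ge0$, this is an analytic Fredholm system of index zero in $(c,p,\varphi)$. Let $\mathcal S_n$ consist of the solutions with $\varepsilon>0$ that are class II waves of index $n$, and those with $\varepsilon=0$ that are period-doubling points of order $n$. Note that $d=2\varepsilon\varphi$. By Theorems~\ref{t1} and~\ref{t2} and Lemma~\ref{sturm}, the set $\mathcal S_n$ is open among the solutions of \eqref{sys} with $\varepsilon\ge0$.

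\emph{Compactness.} We show that $\mathcal S_n\cap\{q(0)\ge\delta\}$ is compact. By Lemma~\ref{bounds}, any sequence in it has a subsequence along which $(c,y)$ converges smoothly.

The limit is not flat. By Crandall \& Rabinowitz (1971), all even waves near the flat state lie on curves that start at $c^2=1/j$, with period $2\pi/j$ and $j$ crests. Those with two crests are $\pi$-periodic, and have $\Lambda_n$ close to $n-\frac12>0$.

By Theorem~\ref{t1}, the limit is therefore of class I or class II. In the second case it has $\varepsilon>0$ and index $n$, by Theorem~\ref{t2}. In the first case the Fredholm property shows that a subsequence of $\varphi/\|\varphi\|$ converges to a nonzero element of the kernel of $L$. By Lemma~\ref{sturm}, this element does not vanish at $u=0$ and has only simple zeros. So $\varphi$ converges, and the limit has order $n$. This proves compactness. Together with Lemma~\ref{sturm}, it also proves the last assertion of the theorem.

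By Lemma~\ref{morse}, the set $\mathcal S_n^0=\mathcal S_n\cap\{\varepsilon=0\}$ is compact.

\emph{Degree.} We compute the mod $2$ degree of Smale (1965) for \eqref{sys} near $\mathcal S_n^0$, at $\varepsilon=0$. Put $\omega=2p(0)/c^2$, which lies in $(0,1)$ for class I waves. As $\omega\to0$ these waves become flat, because $\min q/c\to1$ and $\log(q/c)$ has mean zero. They then lie on the local curve that starts at $c^2=1/2$.

So for small $\omega_0$ there is exactly one class I wave with $\omega=\omega_0$. It is a nondegenerate solution of $F=0$, $\omega=\omega_0$, and $\Lambda_n>0$ whenever $\omega\le\omega_0$. By Lemma~\ref{morse}, there is $\omega_1<1$ such that $\Lambda_n<0$ whenever $\omega\ge\omega_1$. The class I waves with $\omega_0\le\omega\le\omega_1$ form a compact set. By Theorem~\ref{t1}, it has a neighborhood in this slab that contains no other zeros of $F(c,p)$.

By the Sard--Smale theorem, for generic small $(r,\lambda)$ the solutions of $F(c,p)=r$ in this neighborhood form a compact one-dimensional manifold on which $\Lambda_n-\lambda$ has only transversal zeros. Here we use that $\Lambda_n$ is simple, and hence smooth, near its zeros. The manifold has one boundary point on $\omega=\omega_0$, where $\Lambda_n>\lambda$. Its other boundary points lie on $\omega=\omega_1$, where $\Lambda_n<\lambda$. The number of zeros is therefore odd. They correspond one-to-one to the solutions near $\mathcal S_n^0$ of
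\[
F(c,p)=r,\qquad(L-\lambda)\varphi=0,\qquad\varphi(0)=1,
\]
and these solutions are nondegenerate. Hence the degree is one.

\emph{The path.} Suppose that every component of $\mathcal S_n$ that meets $\mathcal S_n^0$ is compact. Since $\mathcal S_n$ is locally compact, $\mathcal S_n^0$ then lies in a compact open subset of $\mathcal S_n$. Homotopy invariance in $\varepsilon$ would make the degree zero. So some such component is not compact.

By Lyapunov--Schmidt reduction, $\mathcal S_n$ is locally a finite-dimensional semianalytic set, and so it is locally path connected. The component therefore contains a path that starts in $\mathcal S_n^0$ and eventually leaves every compact set. Along it $q(0)\to0$. We start the path at the last time at which it meets $\mathcal S_n^0$. This proves (i). Part (iii) follows from Lemma~\ref{morse} and the continuity of the eigenvalues.

\emph{The limit.} Let $t_j\to\infty$. The speeds $c$ are bounded above and below, and the functions $q^3$ are uniformly Lipschitz. By \eqref{two}, Lemma~\ref{lower} and monotonicity on the faces, $q$ is bounded below away from $2\pi\mathbb Z$. So along a subsequence, $c$, $y$ and $W$ converge uniformly, and smoothly away from $2\pi\mathbb Z$.

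The regular critical points of the limit are nondegenerate, and $\theta\ge0$ on a fixed interval to the right of $u=0$. Hence \eqref{pattern} persists, and the limit is a limiting class II wave. The functions $d$ are uniformly positive near $u=0$, and the zeros of their limit are simple by Theorem~\ref{t2}. So the limit has index $n$. Finally, Lemma~\ref{corner} gives $\theta(0+)=\pi/6$, which is a corner of $120$ degrees. This proves (ii).
\end{proof}

\section*{Conclusion}

We have proved that class II Stokes waves form infinitely many disjoint global branches, distinguished by the number of crossings with the half-period shift. For each $n\ge1$, a branch of index $n$ leaves a period-doubling point and approaches a limiting form with a corner of $120$ degrees at every other crest. The crests never merge, split or exchange their order of height, and the lower crest stays smooth. This confirms the conjectures of Semenova (2024) on the number of branches and on their limiting shapes.

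Some of the computed behavior is not proved here. Part (iii) of Theorem~\ref{t3} gives infinitely many singular points on each branch, but we have not shown that they are turning points. The conjectured infinite oscillation of the speed, the Hamiltonian and the height of the lower crest is therefore not established. We also do not show that the branch or the limiting wave of a given index is unique, and we neither use nor prove that the class I waves form a single curve. The stability of class II waves is left for future work.

\end{document}
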